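# Sharp $L^p$ estimates for the Schrödinger maximal function in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $L^2\to L^p$ norm of the Schrödinger maximal operator, up to a factor $R^\varepsilon$, for every dimension $n\ge2$ and every $p\ge 2$. The lower bounds of Du, Kim, Wang and Zhang are optimal. For example, the critical exponent in $\mathbb R^3$ is $30/11$. We also obtain the sharp $L^p_xL^q_t$ estimates for all $2\le p\le q\le\infty$.

## 1. Introduction

Let $n\ge2$, and let $f\in L^2(\mathbb R^n)$ have Fourier support in the unit ball. The quantitative form of Carleson's convergence problem asks for the least $\gamma$ such that
$$\Big\|\sup_{0<t\le R}|e^{it\Delta}f|\Big\|_{L^p(B_R)}\le C_\varepsilon R^{\gamma+\varepsilon}\|f\|_2\qquad(R\ge1,\ \varepsilon>0).\tag{1}$$
Du, Guth and Li [DGL] answered this for $n=2$. Du and Zhang [DZ] answered it for $p=2$ and raised the question for $p>2$. (Endpoint convergence was recently announced in [OA]. We do not use it.)

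Building on Bourgain's example [B], Du, Kim, Wang and Zhang [DKWZ] showed that (1) requires
$$\gamma\ge\gamma_m:=\frac{m}{2(m+1)}-\frac{n+m}{2}\Big(\frac12-\frac1p\Big),\qquad m=1,\dots,n.$$
In particular, $\gamma=0$ requires
$$p\ge p_c(n):=\max_{1\le m\le n}\Big(2+\frac{4}{n-1+m+n/m}\Big).$$
Sufficient conditions for $\gamma=0$ were proved by Wu [W], by Cao, Miao and Wang [CMW], and by Du and Li [DL], whose range was the best known.

| $n$ | [CMW] | [DL] | $p_c(n)$ |
|---|---|---|---|
| 3 | 2.8276 | 2.7429 | $30/11\approx2.7273$ |
| 4 | 2.6575 | 2.5959 | $18/7\approx2.5714$ |
| 5 | 2.5492 | 2.5003 | $42/17\approx2.4706$ |

If $p=2+4/D$, these results reach $D=n+\ln n+O(1)$, whereas $p_c$ corresponds to $D=n+2\sqrt n+O(1)$. We close this gap and find the optimal exponent for every $p$. We also treat mixed norms; for earlier work on these see [LMY, CT, Lin].

**Theorem 1.** *Let $n\ge2$ and $2\le p\le q\le\infty$. Put*
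$$\gamma_*=\frac{n+1}{2p}+\frac1{2q}-\frac n4,\qquad \gamma(p,q)=\max\{0,\gamma_*,\gamma_1,\dots,\gamma_n\}.$$
*If $\hat f$ is supported in the unit ball, then for all $R\ge1$ and $\varepsilon>0$,*
$$\|e^{it\Delta}f\|_{L^p_x(B_R;\,L^q_t[0,R])}\le C_\varepsilon R^{\gamma(p,q)+\varepsilon}\|f\|_2 .$$
*The exponent $\gamma(p,q)$ cannot be lowered.*

For $q=\infty$ we have $\gamma_*=\gamma_1$.

**Corollary 2.** *Let $n\ge2$ and $p\ge2$.*

(a) *Estimate (1) holds with $\gamma=0$ if and only if $p\ge p_c(n)$.*

(b) *The operator $f\mapsto\sup_{0<t<1}|e^{it\Delta}f|$ is bounded from $H^s$ to $L^p(B_1)$ if $s>\frac n2-\frac np+\gamma(p,\infty)$, and from $H^s$ to $L^p(\mathbb R^n)$ if $s>\frac n2-\frac np+2\gamma(p,\infty)$. Neither threshold can be lowered.*

### Method

Given a set $X$ where the solution is large, we follow the responsible wave packets through all scales. We record the growth of their mass, the density of $X$ in their tubes, and the scales at which new independent directions appear.

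Refined decoupling bounds the mass in terms of the density. Polynomial partitioning bounds $|X|$ from below. The second bound contains a free parameter: a scale at which we stop passing to smaller packets and continue partitioning with tubes of fixed width. When this scale is chosen according to the solution, the two bounds match the examples exactly.

Lower-dimensional decoupling is used in the spirit of [DZ], and its combination with a Kakeya-type count goes back to [DGL, DGLZ]. Dimension reduction and transverse equidistribution are ideas of Guth [G2], put in algorithmic form in [HR] and applied to (1) in [CMW]. We prove the versions we need.

### Quoted results

**(A) Polynomial partitioning** [G1, Theorem 1.4]. Given a nonnegative $L^1$ function on $\mathbb R^d$ and $D\ge1$, there is a nonzero polynomial $P$ of degree at most $D$ such that $\{P\ne0\}$ is a union of $\sim D^d$ disjoint open sets on which the function has equal integrals.

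**(B) Refined decoupling** ([GIOW, Theorem 4.2] and [DORZ]; see [K, Theorem 3.1] for this form). Let $1\le k\le n$ and $p_k=2(k+2)/k$. Let $U=\sum U_\tau$ be a sum of wave packets for the paraboloid, adapted to $K\times\dots\times K\times K^2$ tubes $\tau$. Suppose their directions are within angle $E/K$ of a $(k+1)$-dimensional subspace, where $E\ge1$. Let $Y$ be a union of $K$-cubes in a ball of radius $O(K^2)$, each meeting at most $N$ of the dilates $K^\delta\tau$. For $0<\delta\ll\varepsilon$,
$$\|U\|_{L^{p_k}(Y)}\le C_{\varepsilon,\delta}K^\varepsilon E^{n}N^{\frac12-\frac1{p_k}}\Big(\sum\|U_\tau\|_{p_k}^{p_k}\Big)^{1/p_k}.$$

**(C) Fractal $L^2$ estimate** [DZ, Corollary 1.7]. Let $Y$ be a union of lattice unit cubes in a ball of radius $R$, with at most $\Gamma r^n$ cubes in each ball of radius $r\ge1$. For $f$ as above,
$$\|e^{it\Delta}f\|_{L^2(Y)}^2\le C_\varepsilon\Gamma^{\frac2{n+1}}R^{\frac n{n+1}+\varepsilon}\|f\|_2^2.$$
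We need this only for $p<2+\frac4{(n-1)(n+2)}$.

**(D) Quantifier elimination** [BPR, Chapter 14]. A subset of $\mathbb R$ defined by a first-order formula with boundedly many variables and polynomials, of degrees at most $D\ge2$, is a union of $D^{O(1)}$ points and intervals.

**(E) Remez inequality** [BG]. If $P$ has degree $D$, $\Omega\subset\mathbb R^d$ is a ball and $E\subset\Omega$ has positive measure, then $\sup_\Omega|P|\le(4d|\Omega|/|E|)^D\sup_E|P|$.

## 2. A discrete statement

We work with $S(t)=e^{it\Delta/2}$, whose multiplier is $e^{-it|\xi|^2/2}$. Other normalizations differ by conjugation and a dilation of time. Assume $\|f\|_2=1$.

Fix a large integer $H$. Let $\Theta$ be a power of $2$ that is large in terms of $H$, and put
$$J=H^3,\qquad K=\Theta^J,\qquad R=K^{2J}.$$
It suffices to consider such $R$.

Constants in $C$, $O(\cdot)$, $\lesssim$ and $\sim$ do not depend on $H$ unless indicated. We write $x\lessapprox y$ for $x\le\Theta^Cy$. Any factor $(\ln K)^{C(H)}$ is at most $\Theta$, and a product of $J$ factors $\Theta^C$ is $K^C$. A loss of $K^{O(H^2)}=R^{O(1/H)}$ is acceptable. "Negligible" means $O_{N,H}(R^{-N})$ for every $N$. From now on, $\log$ means $\log_K$.

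For $0\le l\le J$ put $w_l=K^l$ and $r_l=K^{2l}$. Fix a Schwartz function $\varphi$, with $\hat\varphi$ supported in $(-1,1)^n$, such that $\{e^{iv\cdot x}\varphi(x-y)\}_{v,y\in\mathbb Z^n}$ is a Parseval frame. A *packet of level $l$* is a triple
$$T=(x_T,t_T,v_T)\in w_l\mathbb Z^n\times(r_l\mathbb Z\cap[0,R))\times w_l^{-1}\mathbb Z^n .$$
Define $\varphi_T$, $c_T$ and the axis $x_T(\cdot)$ by
$$S(t_T)\varphi_T(x)=w_l^{-n/2}e^{iv_T\cdot x}\varphi\Big(\frac{x-x_T}{w_l}\Big),\qquad c_T=\langle f,\varphi_T\rangle,\qquad x_T(t)=x_T+(t-t_T)v_T.$$
For a fixed level and a fixed $t_T$, the $\varphi_T$ form a Parseval frame. For $|t-t_T|\le r_l$,
$$|S(t)\varphi_T(x)|\le C_Nw_l^{-n/2}\big\langle(x-x_T(t))/w_l\big\rangle^{-N}.\tag{2}$$

Put $\theta=1-2/p$ and $\eta=2/p-2/q$.

**Proposition 3.** *Let $X$ be a nonempty set of level-0 packets with a common velocity, identified with points $(x_T,t_T)\in\mathbb Z^{n+1}$. Suppose that $|x_T|\le2R$ and $|c_T|\ge\lambda\ge R^{-10n}$ on $X$. Suppose also that every ball of radius $r\ge1$ contains at most $\Gamma r^n$ points of $X$. Then*
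$$\lambda^2|X|\le K^{O(H^2)}R^{2\gamma(p,q)}|X|^\theta\,\Gamma^\eta .$$

*Proof of Theorem 1.* Expand $f$ in the level-0 frame at time $\lfloor t\rfloor$. Only $O(1)$ velocities occur. By (2), it suffices to bound the $\ell^p_x\ell^q_t$ norm of the coefficients with one velocity, $|x_T|\le2R$ and $|c_T|\ge R^{-10n}$.

Split these according to the dyadic size $\lambda$ of $|c_T|$, and then according to the dyadic number $\Gamma$ of such points above $x_T$. Each resulting set $X$ satisfies the ball condition with constant $O(\Gamma)$. Its squared mixed norm is $\sim\lambda^2|X|^{1-\theta}\Gamma^{-\eta}$. Apply Proposition 3 with $H$ large.

For sharpness, $\gamma\ge0$ is clear, and one wave packet of width $R^{1/2}$ and speed $\sim1$ gives $\gamma\ge\gamma_*$. By Bernstein's inequality in $t$ and translation invariance, the estimate for any $q$ implies the estimate for $q=\infty$ with the same exponent. Hence $\gamma\ge\gamma_m$ by [DKWZ]. ∎

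*Proof of Corollary 2.* The condition $\gamma_m\le0$ is equivalent to $p\ge2+4/(n-1+m+n/m)$. This gives (a).

For (b), use Littlewood–Paley decomposition and rescale frequency $N$ to frequency $1$. The local estimate reduces to (1) with $R=N$ by Lee's time localization [Lee]; see [DL, §1]. The global estimate reduces to (1) with $R=N^2$, by localizing the datum to $R$-balls and using $\ell^2\subset\ell^p$. Conversely, each Sobolev estimate implies the corresponding case of (1) by rescaling. ∎

The rest of the paper proves Proposition 3.

## 3. A regular system of packets

Let $T$ have level $l<J$. Let $t_T^+$ be the largest multiple of $r_{l+1}$ not exceeding $t_T$. Let $\bar x_T$ be the corner of the cube of the grid $w_{l+1}\mathbb Z^n$ containing $x_T$.

- A packet $T'$ of level $l+1$ is a *parent* of $T$, and $T$ is its *child*, if
$$t_{T'}=t_T^+,\qquad|v_{T'}-v_T|_\infty\le2/w_l,\qquad|x_{T'}(t_T)-\bar x_T|\le\Theta w_{l+1}.$$
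- A *block* consists of the level-$l$ packets with given $t_T$, $v_T$ and $\bar x_T$. They all have the same parents.
- A *box* consists of the level-$l$ packets with given $t_T^+$ and $v_T$, and with $x_T(t_T^+)$ in a given cube of the grid $Kw_{l+1}\mathbb Z^n$.
- A *relative* of $T$ is a parent of some packet in the box of $T$.

A packet has $\lessapprox K^{n+2}$ children. They lie in $O(1)$ boxes, and those with a given time lie in $\lessapprox1$ blocks. Each packet has at most $K^C$ relatives and is a relative of at most $K^C$ packets. By (2) and the Fourier supports, non-parents contribute negligibly, even in absolute value, to
$$c_T=\sum_{t_{T'}=t_T^+}c_{T'}\langle\varphi_{T'},\varphi_T\rangle .$$

**Lemma 4.** *There are nonempty finite sets $\mathbb T_l$ of level-$l$ packets, with $\mathbb T_0\subset X$ and $|X|\lessapprox|\mathbb T_0|$, and numbers $\mu_l\ge R^{-C}$, $N_l\ge1$ and $k_l$, such that $|c_T|^2\sim\mu_l$ on $\mathbb T_l$. For $l<J$ and $T\in\mathbb T_l$ the following hold.*

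(a) *$|c_T|\lessapprox\big|\sum c_{T'}\langle\varphi_{T'},\varphi_T\rangle\big|$, where the sum is over the parents of $T$ in $\mathbb T_{l+1}$.*

(b) *$T$ has between $N_l$ and $2N_l$ parents in $\mathbb T_{l+1}$. Each member of $\mathbb T_{l+1}$ has $\lessapprox d_l$ children in $\mathbb T_l$, where*
$$d_l:=N_l|\mathbb T_l|/|\mathbb T_{l+1}|.$$

(c) *$k_l$ is the least $k$ such that the velocities of the relatives of $T$ in $\mathbb T_{l+1}$ lie within $\Theta/w_{l+1}$ of an affine $k$-plane.*

*Proof.* Start with $\mathbb T_0=X$. For $l\ge1$, take all packets with $|c_T|\ge R^{-10n}K^{-C_1l}$. If $C_1=C_1(n)$ is large, (a) holds with constant $2$. Also $|\mathbb T_l|\le R^C$.

We describe a refinement. Partition each $\mathbb T_l$ into classes, starting at $l=J$. At every level, distinguish packets by the dyadic size of $|c_T|$ and by the dyadic size of their number of children in the current system, with zero as a separate size.

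For $l<J$, also assign to each $T$ a class $\mathcal C$ of level $l+1$ whose contribution to the sum in (a) is largest in modulus. Distinguish packets further by $\mathcal C$, by the dyadic number of their parents in $\mathcal C$, and by the integer in (c) computed with $\mathcal C$.

There are at most $(\ln K)^{C(H)}$ classes. Keep the largest class at level 0, and the classes successively assigned to it. The size of $\mathbb T_0$ and the constant in (a) change by at most this factor. The new system has every required property except possibly the bound on children.

Let $E_l$ be the number of parent–child pairs between levels $l$ and $l+1$. Then $1\le E_l\le R^C$, and refinement does not increase $E_l$. So within $O(J^3)$ successive refinements there is one that decreases $\prod E_l$ by a factor of at most $\Theta$. Keep the system it produces.

The members of the new $\mathbb T_{l+1}$ had comparable numbers of children in the preceding system. Each therefore has at most
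$$2E_l^{\rm old}/|\mathbb T_{l+1}|\le2\Theta E_l^{\rm new}/|\mathbb T_{l+1}|\le4\Theta d_l$$
children. ∎

From now on, parents, children and relatives are taken within this system. We have $1\lessapprox d_l\lessapprox K^{n+2}$. Put
$$L_l=\max\Big\{K^{-n},\ \frac{\mu_l|\mathbb T_l|}{\mu_{l+1}|\mathbb T_{l+1}|}\Big\},\qquad\bar L_l=\max\{1,L_l\}.$$

**Lemma 5.** (i) $L_l\lessapprox K^2(d_l/K^{n+2})^{2/(k_l+2)}$.

(ii) *Let $0\le s\le n$, and let $\nu:\mathbb R^n\to\mathbb R^s$ be linear with singular values $\sim1$. Call $T\in\mathbb T_l$ $\nu$-flat if $|\nu(v_{T'}-v_{T''})|\lesssim1/w_{l+1}$ for any two parents $T',T''$ of $T$. A member of $\mathbb T_{l+1}$ has $\lessapprox K^{-s}d_l/L_l$ children $T$ that are $\nu$-flat, have a prescribed time $t_T$, and have $\nu x_T$ in a prescribed ball of radius $w_l$.*

For $s=0$, only the condition on $t_T$ remains.

*Proof.* Both assertions follow from Lemma 4(b) if $L_l=K^{-n}$. So assume $L_l=\mu_ld_l/(N_l\mu_{l+1})$.

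(i) If $k_l=0$, each $T$ has $\lessapprox1$ parents. Since $|\langle\varphi_{T'},\varphi_T\rangle|\lesssim K^{-n/2}$, Lemma 4(a) gives $\mu_l\lessapprox K^{-n}\mu_{l+1}$. This implies (i).

Let $k=k_l\ge1$, and fix a box that meets $\mathbb T_l$. By translation, Galilean transformation and parabolic scaling, normalize $w_l=1$, $v_T=0$ and $t_T^+=0$. Its packets become separated points $z_T$ in a ball of radius $O(K^2)$. Put
$$U=\psi(t/K^2)\,S(t)\sum c_{T'}\varphi_{T'},$$
summed over the relatives of the box. Here $\psi$ is a Schwartz function with $|\psi|\ge1$ on $[0,1]$ and compact Fourier support.

Let $Y$ be the union of the lattice $K$-cubes within distance $K$ of the points $z_T$, $T\in\mathbb T_l$. The Fourier support of $U$ is bounded. So Lemma 4(a) and the locally constant property give
$$\sum_T|c_T|^{p_k}\lessapprox\int_Y|U|^{p_k},$$
with the sum over the members of $\mathbb T_l$ in the box. Negligible tails are absorbed because $\mu_l\ge R^{-C}$.

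Choose $\delta$ so small that $K^\delta\le\Theta^{1/2}$. A dilated tube meeting a cube near $z_T$ then belongs to a parent of $T$. Apply (B) with $N=2N_l$, $E\sim\Theta$ and $\varepsilon=1/J$. Each $T'$ is used by $O(1)$ boxes, so summing gives
$$|\mathbb T_l|\,\mu_l^{p_k/2}\lessapprox N_l^{p_k/2-1}|\mathbb T_{l+1}|\,K^{n+2}(K^{-n}\mu_{l+1})^{p_k/2}.$$
Substituting $N_l=d_l|\mathbb T_{l+1}|/|\mathbb T_l|$ and $1-2/p_k=2/(k+2)$ gives (i).

(ii) It suffices to count within one block. Let $G=S(t_T)\sum c_{T'}\varphi_{T'}$, summed over its parents. Then $\|G\|_2^2\lesssim N_l\mu_{l+1}$. By flatness, the projection of $\operatorname{supp}\hat G$ to $(\ker\nu)^\perp$ has diameter $O(1/w_{l+1})$.

Let $y$ be the center of the prescribed ball. Summing over the packets being counted,
$$\sum_T\mu_l\lessapprox\int|G(x)|^2\Big\langle\frac{\nu x-y}{w_l}\Big\rangle^{-n-1}dx\lesssim K^{-s}\|G\|_2^2.$$
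The first inequality uses Lemma 4(a) and Cauchy–Schwarz. The second is Bernstein's inequality on each translate of $(\ker\nu)^\perp$. The count is thus $\lessapprox K^{-s}N_l\mu_{l+1}/\mu_l=K^{-s}d_l/L_l$. ∎

### Profiles

For integers $0\le a\le J$ define
$$F(a)=\sum_{l<a}\log L_l,\qquad h(a)=2a-F(a),\qquad g(a)=(n+2)a-\sum_{l<a}\log d_l,$$
and interpolate linearly. These functions are $O(1)$-Lipschitz. Informally, $F$ measures the growth of mass, and $K^{-g(a)}$ is the density of the relevant part of $X$ in a tube of level $a$.

Let $M$ be an integer maximizing $F$ on $[0,J]$. Since $\mu_J|\mathbb T_J|\lesssim1$,
$$\log(\lambda^2|X|)\le F(M)+O(1).\tag{3}$$

For $1\le j\le n$, let $\beta_j$ be the least $l<M$ with $k_l\ge j$. Put $\beta_j=M$ if there is none. Then $\beta_1\le\dots\le\beta_n$, and $k_l\le\#\{j:\beta_j\le l\}$ for $l<M$.

By Lemma 5(i), the increments on $[l,l+1]$ satisfy
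$$-O(1/J)\le\Delta g\le\tfrac{k_l+2}2\,\Delta h+O(1/J).$$
Summing gives $h\ge-O(1)$ and, for $a\le M$,
$$g(a)\le h(a)+\frac12\sum_{j=1}^n\big(h(a)-h(\min(\beta_j,a))\big)+O(1).\tag{4}$$

## 4. Random chains of packets

Call $l<M$ *special* if it is one of the $\beta_j$. *Link* $T\in\mathbb T_l$ to all its relatives if $l$ is special, and to its parents otherwise. Put $\Theta_l=K$ if $l$ or $l-1$ is special, and $\Theta_l=\Theta$ otherwise. Then $\prod_l\Theta_l\le K^C$.

A *history of level $l$* is a linked sequence $(T_l,\dots,T_M)$. Each $T\in\mathbb T_l$ begins $N_l\cdots N_{M-1}$ histories, up to a factor $K^{\pm C}$. So the number of level-$l$ histories is $1/\pi_l$ up to such a factor, where
$$\pi_l=(|\mathbb T_M|\,d_l\cdots d_{M-1})^{-1},\qquad \pi_0/\pi_l=K^{g(l)-(n+2)l}.$$

By Lemmas 4(b) and 5(ii), a history of level $l+1$ has
$$\text{at most }\Theta_l^Cd_l\text{ extensions to level }l,\text{ and at most }\Theta_l^Cd_l/\bar L_l\text{ with a given }t_{T_l}.\tag{5}$$
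At special levels these bounds hold trivially.

Choose a level-0 history uniformly at random. Then choose $z=(x,t)$ uniformly in $(x_{T_0},t_{T_0})+[0,1)^{n+1}$. Let $X^*$ be the union of these unit cubes over $X$. Write
$$\omega_l=(T_l,\dots,T_M),\qquad\xi=v_{T_M},\qquad x_{\omega_l}(t)=x_{T_l}+(t-t_{T_l})\xi .$$
Summing the displacements along the links gives
$$\begin{gathered}t\in[t_{T_l},t_{T_l}+r_l),\qquad|\xi-v_{T_l}|\lesssim1/w_l,\\ |x-x_{\omega_l}(t)|\lesssim\Theta_lw_l,\qquad|x-x_{\omega_{l+1}}(t)|\lesssim\Theta_lw_{l+1}.\end{gathered}\tag{6}$$

Put $\kappa=\log\Gamma\ge0$.

**Lemma 6.** *Let $\omega$ be a history of level $l$, let $0\le b\le l$ be an integer, and let $I$ be an interval of length $r_b$.*

(a) *$\mathbf P(\omega_l=\omega,\ z\in E)\le K^C\pi_0|E\cap X^*|$ for every Borel set $E$.*

(b) $\mathbf P(\omega_l=\omega,\ t\in I)\le K^C\pi_l\prod_{b\le a<l}\bar L_a^{-1}$.

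(c) *If $b\ge l/2$, then $\mathbf P(\omega_l=\omega,\ t\in I)\le\pi_lK^{C-(3l-2b-g(l)-\kappa)}$.*

(d) *Let $l<M$. Given $z,T_0,\dots,T_l$, every packet of level $l+1$ linked to $T_l$ has conditional probability at least $K^{-C}$ of being $T_{l+1}$.*

*Proof.* (a) Given $z$ and $\xi$, (6) leaves at most $\Theta_a^C$ choices for each $T_a$. Each level-0 history has probability at most $K^C\pi_0$.

(b) The interval $I$ meets at most two intervals of the grid $r_b\mathbb Z$. Choosing one fixes $t_{T_a}$ for all $a\ge b$. Now count extensions using (5).

(c) By (6), $z$ lies in a union of $K^Cr_b/w_l$ balls of radius $w_l$. Apply (a) and the ball condition.

(d) There are at most $K^C$ such packets. The numbers of histories they begin agree up to a factor $K^C$. ∎

Take $b=l$ in (c), with $I$ the time interval of $\omega$, and sum over $\omega$. This gives
$$g(l)\ge l-\kappa-O(1)\qquad(0\le l\le M).\tag{7}$$

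## 5. A lower bound for $|X|$

**Proposition 7.** *Let $B\in[0,M]$ be an integer. Put $\beta_j'=\min(\beta_j,B)$ and*
$$\sigma(b)=\max\{F(B)-F(b),\ 3B-2b-g(B)-\kappa\},\qquad\sigma_j=\sigma\Big(\frac{B+\beta_j'}2\Big).$$
*There are $b_j\in[B,\max(B,\beta_j)]$ such that*
$$\begin{aligned}\log|X|\ge{}&(n+2)B-g(B)+F(M)-F(B)\\&+\sum_{j=1}^n\big[F(M)-F(b_j)+b_j-B+\sigma_j\big]-O(H^2).\end{aligned}$$

The function $\sigma$ is $O(1)$-Lipschitz, and $\sigma(B)=O(1)$ by (7).

### 5.1. A lemma on polynomials

Part (i) below is a form of Yomdin's quantitative Sard theorem [Y]. Part (ii) is a variant of Guth's bound for transverse intersections [G2]. The proof uses semialgebraic selection, as in [KR].

**Lemma 8.** *Let $Q(x,t)$ be a real polynomial of degree at most $\Theta$. Let $\mathcal R$ be the product of a closed cube of side $w$ and a closed interval of length $r$. Let $\delta,\alpha>0$.*

(i) *The values of $Q$ on $\mathcal R\cap\{|\nabla_xQ|\le\delta,\ |\partial_tQ|\le\alpha\}$ lie in $\Theta^C$ intervals of length $\delta w+\alpha r$.*

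(ii) *The values of $t$ on $\mathcal R\cap\{|Q|\le\delta w,\ |\nabla_xQ|\le\delta,\ |\partial_tQ|\ge\alpha\}$ lie in $\Theta^C$ intervals of length $\delta w/\alpha$.*

*Proof.* For each value $y$ in question, let $z(y)=(x(y),t(y))$ be the lexicographically least point of the compact set at which that value is attained. This map is semialgebraic, hence $C^1$ outside a finite set.

Being $C^1$ and the sign of a derivative are first-order conditions. So by (D), the set of values splits into $\Theta^C$ points and intervals such that, on each interval, $z$ is $C^1$ and its coordinates and $Q\circ z$ are monotone.

On such an interval the chain rule gives $1\le\delta|x'|+\alpha|t'|$ in case (i), and $\alpha\le|(Q\circ z)'|+\delta|x'|$ in case (ii). Integrate, using monotonicity. ∎

### 5.2. Cells

At each stage of the construction we have a level $l$, an integer $m\in[0,n]$, finitely many disjoint Borel sets $O\subset X^*$ called *cells*, and an event $\mathcal N$ of discarded outcomes.

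An outcome is *live* if it is outside $\mathcal N$ and $z$ lies in a cell. Let $\mathcal H(O)$ be the set of values of $\omega_l$ over live outcomes with $z\in O$. Put
$$W(O)=\pi_l|\mathcal H(O)|,\qquad W_{\max}=\max_OW(O),\qquad W_\Sigma=\sum_OW(O),\qquad\rho=\mathbf P\Big(z\in\bigcup O\Big).$$
Our aim is to make $W_{\max}$ small while keeping the probability of being live at least $K^{-C}$.

Each cell carries a set $\Lambda$ of $m$ spatial coordinates. For $m<j\le n$ it also carries a polynomial $Q_j$ of degree at most $\Theta$ and a vector $\nu_j\in\mathbb R^n$, with
$$|\nu_j|\sim1,\qquad|\nu_{m+1}\wedge\dots\wedge\nu_n|\sim1,\qquad|\nabla_xQ_j-\nu_j|\le1/K\ \text{ on }O.\tag{8}$$
Subcells inherit these data.

There are also numbers $\alpha_n\le\dots\le\alpha_{m+1}$, common to all cells. Writing $D_v=\partial_t+v\cdot\nabla_x$, every live outcome satisfies
$$|D_\xi Q_j(z)|\le\alpha_j,\qquad|D_{v_{T'}}Q_j(z)|\le\alpha_j+C/w_{a+1}\tag{9}$$
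for all $a<M$ and all $T'\in\mathbb T_{a+1}$ linked to $T_a$.

Initially $l=M$, $m=n$ and $\mathcal N=\varnothing$, and the only cell is $X^*$. Thus $\rho=1$ and $W_{\max}=W_\Sigma\le1$.

We use three operations, called cuts, drops and descents. There will be $O(J^2)$ cuts, at most $n$ drops and at most $J$ descents. Each multiplies the number of cells by at most $R^C$.

### 5.3. Cuts and drops

An *attempt*, made when $m\ge1$, proceeds as follows. For each cell $O$, apply (A) with degree $\Theta$ to the density of $(x_\Lambda,t)$ on the event $z\in O$. This gives a polynomial $P$ and open sets $V$, which we pull back to $\mathbb R^{n+1}$, with
$$\mathbf P(z\in O\cap V)\lesssim\Theta^{-m-1}\,\mathbf P(z\in O).$$
The *wall* of $O$ consists of the points $(x,t)\in O$ for which $P(\cdot,t)$ has a zero within distance $K^2w_l$ of $x$. If the walls have total probability at most $\rho/2$, we make a cut. Otherwise we make a drop.

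**Cut.** Replace each $O$ by the sets $O'=(O\cap V)\setminus\text{wall}$. If $z\in O'$, then by (6) the segment from $z$ to $(x_{\omega_l}(t),t)$ contains no zero of $P$. Hence
$$(x_{\omega_l}(t),t)\in V.\tag{10}$$
A line meets at most $\Theta+1$ of the sets $V$. Therefore $\sum_{O'\subset O}W(O')\le2\Theta W(O)$.

Delete those $O'$ with $W(O')>C_2\Theta^{-m}W(O)$. There are at most $2\Theta^{m+1}/C_2$ of them. For large $C_2$, their total probability is at most $\mathbf P(z\in O)/4$. Thus
$$\rho^{\rm new}\ge\rho/4,\qquad W_{\max}^{\rm new}\lesssim\Theta^{-m}W_{\max},\qquad W_\Sigma^{\rm new}\le2\Theta W_\Sigma.\tag{11}$$

**Drop.** This operation lowers $m$ by one. It uses a number $\alpha_m$, at least as large as the earlier $\alpha_j$, which will be chosen so that
$$W_\Sigma\,\pi_l^{-1}\sup_{\omega,\ |I|=w_l/\alpha_m}\mathbf P(\omega_l=\omega,\ t\in I)\le K^{C-H}.\tag{12}$$

At a wall point $z$ with $P(z)\ne0$, some derivative $Q=\partial_x^\iota P$, $|\iota|\ge0$, satisfies
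$$|Q(z)|<CK^2w_l|\nabla_xQ(z)|.$$
Otherwise $|\partial_x^\iota P(z)|\le(CK^2w_l)^{-|\iota|}|P(z)|$ for every $\iota$. For large $C$, Taylor's formula would then exclude a zero within distance $K^2w_l$.

Apply (E) to each nonzero polynomial $|\nabla_xQ|^2$ on a ball of radius $CR$. There are $R^{O_H(1)}$ cells, and the density of $z$ is at most $1$. So, outside a set of negligible probability, each $|\nabla_xQ|$ takes only $O_H(\Theta\ln R)\le K$ dyadic sizes.

Label each remaining wall point by $Q$, by this dyadic size, and by a $1/K$-approximation in $\mathbb R^\Lambda$ to $\nabla_xQ$ divided by that size. At most $K^C$ labels are needed for each cell. Replace each cell by the part of its wall with the most probable label. This decreases $\rho$ by a factor of at most $K^C$.

After dividing by the dyadic size, we have a polynomial $Q_m$ and a vector $\nu_m\in\mathbb R^\Lambda$ with
$$|Q_m|\lesssim K^2w_l,\qquad|\nabla_xQ_m-\nu_m|\le1/K,\qquad|\nu_m|\sim1$$
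on the new cell. Remove from $\Lambda$ a coordinate in which $\nu_m$ has largest modulus. In the removed coordinates, the $\nu_j$ form a triangular matrix with diagonal entries of size $\sim1$. This gives (8).

Let $\mathcal E$ be the event that $z$ lies in a cell and $|D_\xi Q_m(z)|>\alpha_m$. Fix $O$ and $\omega\in\mathcal H(O)$. Lemma 8(ii), in the coordinates $(x-x_\omega(t),t)$, confines the corresponding times to $K^C$ intervals of length $w_l/\alpha_m$. By (12),
$$\mathbf P(\mathcal E)\le\mathbf P(\mathcal N)+K^{C-H}.$$

Now add to $\mathcal N$ all outcomes with $z$ in a cell that violate (9) for $j=m$. Suppose the second inequality fails for some $a$ and $T'$. By (6), every outcome with the same $z,T_0,\dots,T_a$ and with $T_{a+1}=T'$ belongs to $\mathcal E$. Lemma 6(d) therefore bounds the added probability by $JK^C\mathbf P(\mathcal E)$.

This completes the drop. It increases neither $W_{\max}$ nor $W_\Sigma$.

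Descents will change neither $\rho$ nor $\mathcal N$. Since there are at most $n$ drops, we always have $\rho\ge K^{-C}$ and $\mathbf P(\mathcal N)\le K^{C-H}$. For large $H$, it follows that
$$\mathbf P(\text{live})\ge K^{-C}.\tag{13}$$

We claim that a drop from $m$ to $m-1$ forces
$$\alpha_m>K^{-\beta_m-1}\qquad\text{if }\beta_m<M.\tag{14}$$
Suppose not. Take a live outcome after the drop, and put $a=\beta_m$. This level is special, so (9) applies to every relative of $T_a$. Their velocities $v$ satisfy
$$|\partial_tQ_j(z)+v\cdot\nabla_xQ_j(z)|\lesssim1/w_{a+1}\qquad(m\le j\le n).$$
By (8), they lie within $O(1/w_{a+1})$ of an affine $(m-1)$-plane. This contradicts $k_a\ge m$.

### 5.4. Descents

A descent passes from level $l+1$ to level $l$. Call an index $j>m$ *tangent* if $\alpha_j\le1/w_{l+1}$. Let $s$ be the number of tangent indices. Collect their polynomials and vectors into maps $Q$ and $\nu$ with values in $\mathbb R^s$.

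Split each cell according to the interval of the grid $r_l\mathbb Z$ containing $t$ and the cube of the grid $w_l\mathbb Z^s$ containing $Q(z)$. From then on use histories of level $l$.

**Lemma 9.** (a) *A descent multiplies $W_{\max}$ by at most $\Theta_l^CK^{-s}L_l^{-1}$.*

(b) *Suppose $u$ cuts were made at level $l+1$, with $\Theta^u\le\bar L_l$. After the descent, $W_\Sigma$ is at most $\Theta_l^C$ times its value on arrival at level $l+1$.*

*Proof.* (a) This is trivial if $\Theta_l=K$, so assume $\Theta_l=\Theta$. Fix a new cell $O'\subset O$, with time interval $[t_0,t_0+r_l)$, and fix $\omega\in\mathcal H(O)$. Consider live outcomes with $z\in O'$ and $\omega_{l+1}=\omega$.

Put $y=x-(t-t_0)\xi$. By (6), $y=x_{T_l}+O(\Theta w_l)$, and $y$ ranges over a cube of side $O(\Theta w_{l+1})$. For tangent $j$, consider $Q_j-\nu_j\cdot y$ as a polynomial in $(y,t)$. At our points, its $y$-gradient is at most $1/K$ and its $t$-derivative is at most $1/w_{l+1}$ in modulus.

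By Lemma 8(i), its values lie in $\lessapprox1$ intervals of length $w_l$. The values of $Q_j$ on $O'$ lie in one such interval. Hence $\nu x_{T_l}$ lies in $\lessapprox1$ balls of radius $w_l$.

Moreover, $T_l$ is $\nu$-flat. Indeed, for two parents $T',T''$, (8) and (9) give
$$|\nu_j\cdot(v_{T'}-v_{T''})|\le|D_{v_{T'}}Q_j(z)-D_{v_{T''}}Q_j(z)|+\frac C{Kw_l}\lesssim\frac1{w_{l+1}}.$$
Lemma 5(ii) leaves $\lessapprox K^{-s}d_l/L_l$ choices for $T_l$. Since $\pi_l=\pi_{l+1}/d_l$, this proves (a).

(b) Fix a cell $O$ and a history $\omega\in\mathcal H(O)$ as they were on arrival at level $l+1$. Just before the descent, there are at most $(2\Theta)^u\lessapprox\bar L_l$ disjoint time intervals, each labeled by a current subcell of $O$, with the following property. For every live outcome with $z\in O$ and $\omega_{l+1}=\omega$, the time $t$ lies in one of the intervals, and $z$ lies in its label.

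This follows by induction from (10). At a cut, divide each interval at the zeros of $P(x_\omega(t),t)$, where $P$ belongs to its label. If this polynomial vanishes identically, omit the interval. A drop only shrinks the labels.

Count pairs consisting of an extension of $\omega$ to level $l$ and a labeled interval that meets the time interval of the extension. The number of labeled intervals meeting a given interval is at most one plus the number of their endpoints in it. By (5), the number of pairs is at most
$$\Theta_l^Cd_l+2(2\Theta)^u\,\Theta_l^Cd_l/\bar L_l\le\Theta_l^{C'}d_l .$$

For each pair, apply Lemma 8(i) to the tangent $Q_j$ on the level-$l$ tube in (6), in the coordinates $(x-x_{\omega_l}(t),t)$. By (8) and (9), the live values of $Q$ lie in $\Theta_l^C$ cubes of side $w_l$. So each pair accounts for at most $\Theta_l^C$ new cells. Multiply by $\pi_l$ and sum over $O$ and $\omega$. ∎

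### 5.5. Proof of Proposition 7

Call $l$ *good* if $l+1\ge H^2$ and
$$\sum_{a=l+1-H^2}^{l}\log\bar L_a\ge H.$$
The other levels satisfy
$$\sum_{l\text{ not good}}\log\bar L_l=O(H^2).\tag{15}$$
To see this, cover those with $l+1\ge H^2$ greedily from above by disjoint windows of $H^2$ levels, each ending at a level that is not good. There are at most $J/H^2=H$ windows, and each contributes less than $H$. The first $H^2$ levels contribute $O(H^2)$.

**First phase.** For $l=M-1,\dots,B$, do the following at level $l+1$. If $l$ is good, make attempts until $\lfloor J\log\bar L_l\rfloor$ cuts have occurred or $m=0$. In any drop use
$$\alpha_m=K^{2H^2-(l+1)}.$$
Then descend, whether or not $l$ is good.

By (11) and Lemma 9(b), $W_\Sigma\le K^C$ throughout this phase. Since $w_{l+1}/\alpha_m=r_{l+1-H^2}$, Lemma 6(b) gives (12).

**Second phase.** Stay at level $B$, and let $u$ be the number of cuts made so far in this phase. Continue while $m\ge1$ and some integer $b\in[B/2,B]$ satisfies
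$$\sigma(b)\ge u/J+H.$$
Take the largest such $b$ and make an attempt. In a drop use
$$\alpha_m=K^{2H^2+B-2b}.$$

Here $W_\Sigma\le K^{C+u/J}$ and $w_B/\alpha_m\le r_b$. So Lemma 6(b) and (c) give (12). This phase ends after $O(J^2)$ cuts because $\sigma=O(J)$. The chosen values of $\alpha$ never decrease during the two phases, as required.

**Accounting.** Let $G_j$ be $1/J$ times the number of cuts made while $m\ge j$, plus the number of descents at which $j$ is tangent. By (11) and Lemma 9(a), at the end
$$-\log W_{\max}\ge F(M)-F(B)+\sum_jG_j-O(1).$$
By (13) and Lemma 6(a),
$$K^{-C}\le\sum_O|\mathcal H(O)|\,K^C\pi_0|O|\le K^C\frac{\pi_0}{\pi_B}W_{\max}|X|.$$
It remains to show that
$$G_j\ge F(M)-F(b_j)+b_j-B+\sigma_j-O(H^2).\tag{16}$$

Suppose first that the drop from $j$ to $j-1$ occurs in the first phase, at level $b>B$. By (15), the earlier cuts contribute at least $F(M)-F(b)-O(H^2)$. Since $\alpha_j=K^{2H^2-b}$, the index $j$ is tangent in at least $b-B-2H^2$ descents.

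By (14), or trivially if $\beta_j=M$, we have $b\le\beta_j+O(H^2)$. Hence $B-\beta_j'=O(H^2)$ and $\sigma_j=O(H^2)$. So (16) holds with $b_j=\min(b,\max(B,\beta_j))$.

In the remaining case take $b_j=B$. The first phase contributes at least $F(M)-F(B)-O(H^2)$. Let $u_j$ be the number of cuts made in the second phase while $m\ge j$. Then
$$\sigma(b')<u_j/J+H\quad\text{for all integers }b'\text{ with }\tfrac{B+\beta_j}2+H^2+1<b'\le B.$$
If the drop from $j$ never occurs, this is the stopping rule. If it occurs, this follows from (14) and the maximality of $b$.

If there is no such $b'$, then $B-\beta_j'=O(H^2)$. In either case the Lipschitz property of $\sigma$ gives $u_j/J\ge\sigma_j-O(H^2)$. This proves (16). ∎

## 6. Choosing the level $B$

In this section, inequalities are understood up to additive errors $O(H^2)$. Write
$$\chi=\log|X|,\qquad\phi=\log(\lambda^2|X|),\qquad\Phi_m(a,y)=(n+2m)a-\tfrac{m(m+1)}2\,y .$$
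Let $A$ be an integer maximizing $F(a)-a$ on $[0,M]$, and put $\tau=F(M)-F(A)$. Then
$$0\le\tau\le M-A,\qquad h(A)\le A.$$

**Lemma 10.** *For each $1\le m\le n$,*
$$\chi\ge\Phi_m(A,h(A))-2(m-1)\kappa+(n+1)\tau .$$

*Proof.* Let $B$ be the largest maximizer of $F(a)-\frac{2m}{m+1}a$ on $[\min(\beta_m,A),A]$. It is an integer. If $B<A$, then $m\ge2$ and $\beta_m\le B$.

Apply Proposition 7. By the choice of $A$, every $j$ satisfies
$$F(M)-F(b_j)+b_j-B\ge\tau+A-B.$$
If $B<A$ and $j\le m$, then $b_j=B$, and the left side equals $\tau+F(A)-F(B)$. Thus, in all cases, $\chi\ge(n+1)\tau+\mathrm I+\mathrm{II}$, where
$$\mathrm I=(m+1)(F(A)-F(B))+(n-m)(A-B),\qquad\mathrm{II}=(n+2)B-g(B)+\sum_j\sigma_j .$$

Put $\delta=h(A)-h(B)$. The choice of $B$ gives $\delta\ge\frac2{m+1}(A-B)$. Therefore
$$\mathrm I-\Phi_m(A-B,\delta)=(m-2)\Big(\frac{m+1}2\,\delta-(A-B)\Big)\ge0.\tag{17}$$
For $m=1$ this expression vanishes, because $B=A$.

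To bound $\mathrm{II}$, first let $j<m$. By (7) and (4),
$$\beta_j'-\kappa\le g(\beta_j')\le\tfrac{j+1}2h(\beta_j')\le\tfrac m2h(\beta_j').$$
The second term in the definition of $\sigma$ gives
$$\sigma_j\ge2B-g(B)-\kappa-\beta_j'\ge2B-g(B)-2\kappa-\tfrac m2h(\beta_j').$$

Now let $j\ge m$. By the choice of $B$, we have $F(B)-F(a)\ge\frac{2m}{m+1}(B-a)$ on $[\beta_j',B]$. Using this at the midpoint and then at the left endpoint,
$$\sigma_j\ge\tfrac m{m+1}(B-\beta_j')\ge\tfrac m2\big(h(B)-h(\beta_j')\big).$$

Summing over $j$ gives
$$\mathrm{II}\ge(n+2m)B-mg(B)-2(m-1)\kappa-\tfrac{m(m-1)}2h(B)+\tfrac m2\sum_{j=1}^n\big(h(B)-h(\beta_j')\big).$$
By (4), the last term is at least $m(g(B)-h(B))$. Hence $\mathrm{II}\ge\Phi_m(B,h(B))-2(m-1)\kappa$. Add (17) and use the linearity of $\Phi_m$. ∎

*Proof of Proposition 3.* Put
$$y=\max(h(A),0)=h(A)+O(1),\qquad\kappa'=\min(\kappa,A-y),\qquad a=A-\kappa'.$$
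Then $0\le y\le a$ and $a+\tau\le J-\kappa'$. If $y<a$, then $\kappa'=\kappa$. By (3) and Lemma 10,
$$\phi-2\kappa'\le2a-y+\tau,\qquad\chi-(n+2)\kappa'\ge\Phi_m(a,y)+(n+1)\tau.\tag{18}$$
The second inequality holds for $m=1$, and for every $m\le n$ when $y<a$.

For $0\le\vartheta\le1$ let
$$e_m(\vartheta)=\frac{2m}{m+1}-(n+m)\vartheta,\qquad e=\max\{0,e_1,\dots,e_n\}.$$
We claim that
$$\phi-2\kappa'-\vartheta\big(\chi-(n+2)\kappa'\big)\le e(\vartheta)(J-\kappa').\tag{19}$$
By (18), the left side is at most
$$\big[2a-y-\vartheta\,\Phi_m(a,y)\big]+e_1(\vartheta)\,\tau .$$
The bracket is affine in $y$. It equals $e_m(\vartheta)a$ at $y=\frac{2a}{m+1}$, and for $m\ge2$ it equals $e_{m-1}(\vartheta)a$ at $y=\frac{2a}m$.

If $y=a$, take $m=1$. If $\frac{2a}{n+1}\le y<a$, take $m\in[2,n]$ with $\frac{2a}{m+1}\le y\le\frac{2a}m$. In both cases the bracket is at most $e(\vartheta)a$, and (19) follows.

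Finally suppose $y<\frac{2a}{n+1}$, so that $\kappa'=\kappa$. Take $m=n$, and put $\vartheta_0=\frac2{n(n+1)}$. For $\vartheta\ge\vartheta_0$ the bracket is nondecreasing in $y$, so it is at most $e_n(\vartheta)a$, and (19) follows again.

On $[0,\vartheta_0]$ we have $e=e_n$, so both sides of (19) are affine in $\vartheta$. It therefore suffices to check $\vartheta=0$. The locally constant property and (C), applied to translates of $X^*$, give
$$\phi\le\frac2{n+1}\kappa+\frac{2n}{n+1}J.$$
This is exactly (19) at $\vartheta=0$. The claim is proved.

Now take $\vartheta=\theta$. We have $e_m(\theta)=4\gamma_m$ and $2-(n+2)\theta-\eta=4\gamma_*$. Since $\eta\ge0$ and $\kappa'\le\kappa$, (19) gives
$$\phi-\theta\chi-\eta\kappa\le e(\theta)(J-\kappa')+4\gamma_*\kappa'+O(H^2)\le4\gamma(p,q)J+O(H^2).$$
As $R=K^{2J}$, this is Proposition 3. The proof of Theorem 1 is complete. ∎
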